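\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,citecolor=green,linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Cap}{{\rm Cap}}
\renewcommand{\div}{{\rm div}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Hess}{{\rm Hess}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
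\newtheorem{remark}[theorem]{Remark}

\title{Removable sets for the $\sf RCD$ condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A lower Ricci bound on an incomplete manifold passes to the metric completion, as an $\RCD$ condition, whenever the missing set has zero $2$-capacity in a logarithmically strengthened sense. The power of the logarithm is sharp. As consequences, sets of codimension greater than two are removable for $L^\infty$ metrics, singular K\"ahler--Einstein spaces are $\RCD$ in every dimension, and the regular locus of a projective klt Calabi--Yau variety has virtually abelian fundamental group.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The second order calculus on $\RCD$ spaces developed in \cite{Gigli} does not see sets of zero $2$-capacity. Debin, Gigli and Pasqualetto \cite{DGP} showed that Sobolev vector fields are defined up to such sets, and the measure-valued Ricci curvature of \cite{Savare,Gigli} gives them no mass. This suggests a converse question: in order to recognise an $\RCD$ space, is it enough to check the curvature bound outside a set of zero capacity?

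Many singular spaces present themselves in exactly this form. One is given a smooth incomplete manifold $M$ with $\Ric\geq K$, and knows little about the set $Z$ needed to complete it, except that it is small. Taken literally the question has a negative answer, as a flat cone of angle larger than $2\pi$ shows. The problem is to find out how much more than zero capacity is needed.

The difficulty was isolated by Honda \cite{Honda}, see also \cite{HS}. Cut-off functions of small energy allow one to integrate Bochner's formula across $Z$ only for functions whose gradient is already known to be bounded. Everything thus depends on a Lipschitz estimate near $Z$ for solutions of linear equations. This has been obtained from additional structure: for stratified spaces in \cite{BKMR}, for uniformly Euclidean metrics under restrictions on $Z$ in \cite{DWWW,AS}, and for singular K\"ahler metrics either under approximation hypotheses \cite{Sz,GS} or in complex dimension three \cite{FGS}. The direct linear argument has a built-in limitation. If $u$ is harmonic and $\Ric\geq0$, the least power of $|\nabla u|$ that Bochner's formula makes subharmonic is $\frac{n-2}{n-1}$. Since a priori $|\nabla u|$ may be as large as the inverse of the distance to $Z$, this disposes only of sets of codimension larger than $3-\frac1{n-1}$.

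We show that a logarithm more than zero capacity suffices. The completion of $M$ is an $\RCD$ space as soon as $Z$ can be cut off by functions $\chi_j$ with
\[
\int|\nabla\chi_j|^2\log^\gamma\big(e+|\nabla\chi_j|\big)\,\d\mm\longrightarrow0\qquad\text{for some }\gamma>1,
\]
and the statement is false for $\gamma=1$. Apart from the volume growth bound which is part of the definition of $\RCD$ space, nothing else is required: no doubling, no Poincar\'e or Sobolev inequality, no description of the metric near $Z$.

\bigskip

The paper is organised as follows.
\begin{itemize}
\item[o)] We identify the Sobolev space of the completion and recall how the $\RCD$ condition reduces to a Lipschitz bound for the resolvent of the Laplacian (Proposition \ref{prop:criterion}). This part follows \cite{Honda}.

\item[i)] We prove the Lipschitz bound (Theorem \ref{thm:lip}). The idea is to give up the linear equation where the gradient is large. We replace $\frac12|\nabla u|^2$ by an integrand which agrees with it for $|\nabla u|\leq1$ and then grows almost linearly. For the resulting equation, the error made in cutting off $Z$ involves only a power of $\log|\nabla u|$, instead of a power of $|\nabla u|$. The maximum principle then gives $|\nabla u|\leq1$ in the limit, so that the modification was never active.

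\item[ii)] The removability theorem follows (Theorem \ref{thm:main}). For uniformly Euclidean metrics it applies to every closed set of Hausdorff codimension greater than two (Corollary \ref{cor:Linfty}), which is the optimal range.

\item[iii)] The logarithmic condition is weak enough to be verified by elementary pluripotential theory. We obtain:
\begin{itemize}
\item[a)] Every singular K\"ahler--Einstein metric on a compact K\"ahler space with klt singularities defines a non-collapsed $\RCD$ space (Corollary \ref{cor:KE}). This is the problem studied in \cite{Sz,GS,FGS}. No approximation hypothesis or restriction on the dimension is needed.
\item[b)] If $Y$ is a projective klt variety with torsion canonical class, then $\pi_1(Y_{\rm reg})$ is virtually abelian (Theorem \ref{thm:pi1}). See \cite{GGK} for this question and for partial results.
\end{itemize}

\item[iv)] We return to \cite{DGP}, whose final example shows that, in the presence of a boundary, the capacitary tangent module need not have constant dimension and critical sets of harmonic functions need not be expected to have zero capacity. Neither phenomenon occurs on the spaces considered here (Proposition \ref{prop:module}).
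\end{itemize}

\bigskip

The ingredients of i) are classical when taken separately. That $|\nabla u|$ is a subsolution of the linearised equation is Bernstein's method \cite{LU}. Modifying a nonlinearity outside the range of an expected estimate is a standard device. That a bounded flux helps in removing singularities is familiar from the minimal surface equation \cite{DGS}. To the best of our knowledge their use for the present problem, and the results in i)--iii) in this generality, are new. We do not treat the case in which the complement of $Z$ is only locally $\RCD$, nor K\"ahler metrics with cone singularities along divisors.

\section{Preliminaries}

\subsection{\texorpdfstring{$\sf RCD$}{RCD} spaces and capacity}
A metric measure space $(\X,\sfd,\mm)$ is a complete separable metric space with a Borel measure of full support, finite on bounded sets. We denote by $W^{1,2}(\X)$ its Sobolev space and by $|Df|$ the minimal weak upper gradient. We use their description by relaxation of the slopes of Lipschitz functions \cite{AGS14}. The capacity $\Cap(E)$ is the infimum of $\|f\|^2_{W^{1,2}(\X)}$ among functions with $f\geq1$ $\mm$-a.e.\ on a neighbourhood of $E$.

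\begin{definition}[$\RCD$ spaces]\label{def:rcd}
Let $K\in\R$ and $N\in[1,\infty]$. The space $(\X,\sfd,\mm)$ is $\RCD(K,N)$ provided:
\begin{itemize}
\item[$\rm i)$] $\int e^{-c\,\sfd^2(o,\cdot)}\,\d\mm<\infty$ for some $c>0$ and $o\in\X$.
\item[$\rm ii)$] $W^{1,2}(\X)$ is a Hilbert space.
\item[$\rm iii)$] Every $f\in W^{1,2}(\X)$ with $|Df|\leq1$ has a $1$-Lipschitz representative.
\item[$\rm iv)$] If $u\in D(\Delta)$ has $\Delta u\in W^{1,2}(\X)$, and $h\in D(\Delta)$ is non-negative with $h,\Delta h\in L^\infty(\mm)$, then
\begin{equation}\label{eq:BE}
\frac12\int|Du|^2\Delta h\,\d\mm\geq\int h\Big(\la\nabla u,\nabla\Delta u\ra+K|Du|^2+\frac{(\Delta u)^2}N\Big)\d\mm.
\end{equation}
\end{itemize}
It is \emph{non-collapsed} if moreover $\mm=\mathcal H^N$.
\end{definition}
For the equivalence with the definition by optimal transport see \cite{AGS15,EKS,AMS,CM}. When $N<\infty$ these spaces are proper and geodesic, and they satisfy the Bishop--Gromov and Bonnet--Myers theorems \cite{Sturm} and the splitting theorem \cite{GigliSplit}.

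\subsection{Incomplete manifolds and their completions}
Throughout, $(M,g)$ is a connected smooth Riemannian manifold of dimension $n\geq2$, without boundary and possibly incomplete. We put $\mm:=e^{-V}{\rm vol}_g$ with $V$ smooth. The operators $\div$ and $\Delta=\div\nabla$ are those associated with $\mm$, and integrals are taken with respect to $\mm$ unless otherwise stated. For $N\in[n,\infty]$ let
\[
\Ric_N:=\Ric+\Hess\,V-\frac{\d V\otimes\d V}{N-n},
\]
where $N=n$ is allowed only if $V$ is constant, in which case $\Ric_n=\Ric$. Commuting covariant derivatives gives, for smooth vector fields $W$ and $\Phi$,
\begin{equation}\label{eq:commute}
\div(\nabla_\Phi W)=\la\Phi,\nabla\div W\ra+\tr(\nabla W\circ\nabla\Phi)+\Ric_\infty(W,\Phi).
\end{equation}
The choice $W=\Phi=\nabla u$ is Bochner's formula:
\begin{equation}\label{eq:bochner}
\frac12\Delta|\nabla u|^2-\la\nabla u,\nabla\Delta u\ra=|\Hess\,u|^2+\Ric_\infty(\nabla u,\nabla u)\geq\frac{(\Delta u)^2}N+\Ric_N(\nabla u,\nabla u).
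\end{equation}

Let $(\X,\sfd)$ be the completion of $M$ with respect to the Riemannian distance. The set $Z:=\X\setminus M$ is closed, and we extend $\mm$ by setting $\mm(Z):=0$. We fix $o\in M$ and make the standing assumption
\begin{equation}\label{eq:growth}
\int e^{-c\,\sfd^2(o,\cdot)}<\infty\qquad\text{for some }c>0.
\end{equation}
This holds if $\mm(M)<\infty$, and it is necessary for $\X$ to be $\RCD$. We write ${\rm Lip}_c(M)$ for the Lipschitz functions whose support is a compact subset of $M$.

\begin{definition}[$\gamma$-polar sets]\label{def:polar}
Let $\gamma\geq0$. We say that $Z$ is \emph{$\gamma$-polar} if there are $\chi_j\in{\rm Lip}_c(M)$ with $0\leq\chi_j\leq1$ such that $\chi_j\to1$ $\mm$-a.e.\ and
\[
\lim_{j\to\infty}\int_B|\nabla\chi_j|^2\log^\gamma\big(e+|\nabla\chi_j|\big)=0\qquad\text{for every bounded set }B\subset M.
\]
\end{definition}
The condition becomes stronger as $\gamma$ increases. It holds for every $\gamma$ if $\nabla\chi_j\to0$ in $L^q(B)$ for some $q>2$ and every bounded $B$.

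\begin{lemma}[Global cut-off functions]\label{lem:cutoff}
If $Z$ is $\gamma$-polar, then there are $\xi_j\in{\rm Lip}_c(M)$ with $0\leq\xi_j\leq1$ and $\xi_j\to1$ $\mm$-a.e., and Borel functions $a_j\geq0$, such that
\begin{equation}\label{eq:cutoff}
|\nabla\xi_j|\leq a_j+\frac1j,\qquad\int a_j^2\log^\gamma(e+a_j)\longrightarrow0.
\end{equation}
In particular,
\begin{equation}\label{eq:cutoff2}
\int w^2|\nabla\xi_j|^2\longrightarrow0\qquad\text{for every }w\in L^2(\mm)\cap L^\infty(\mm).
\end{equation}
\end{lemma}
\begin{proof}
Pass to a subsequence for which the integral in Definition \ref{def:polar}, taken on $B_{2j}(o)$, is at most $1/j$. Put $\zeta_j:=(2-\sfd(o,\cdot)/j)^+\wedge1$ and $\xi_j:=\zeta_j\chi_j$. Let $a_j$ be equal to $|\nabla\chi_j|$ on $B_{2j}(o)$ and to zero elsewhere. Then \eqref{eq:cutoff} holds, and the integral in \eqref{eq:cutoff2} is at most $2\|w\|_{L^\infty}^2\int a_j^2+2j^{-2}\|w\|^2_{L^2}$.
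\end{proof}

Let $H$ be the Hilbert space of those $u\in L^2(\mm)$ whose distributional gradient on $M$ is in $L^2(\mm)$.

\begin{proposition}[Sobolev space of the completion]\label{prop:sobolev}
Suppose that $Z$ is $0$-polar. Then:
\begin{itemize}
\item[$\rm i)$] $\xi_ju\to u$ in $H$ for every bounded $u\in H$, and $C_c^\infty(M)$ is dense in $H$.
\item[$\rm ii)$] $W^{1,2}(\X)=H$, with $|Du|=|\nabla u|$ $\mm$-a.e.
\item[$\rm iii)$] Items $\rm i)$, $\rm ii)$, $\rm iii)$ of Definition \ref{def:rcd} hold, and $\Cap(Z)=0$.
\end{itemize}
\end{proposition}
\begin{proof}\ \\
{\bf (i)} The convergence follows from \eqref{eq:cutoff2}. Density follows by truncation and mollification.\\
{\bf (ii)} The slope of a Lipschitz function $f$ on $\X$ equals $|\nabla f|$ a.e.\ on $M$. By weak lower semicontinuity, $W^{1,2}(\X)\subset H$ with $|\nabla u|\leq|Du|$. Elements of $C^\infty_c(M)$, extended by zero, are Lipschitz on $\X$, so (i) gives the opposite inclusion and inequality.\\
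{\bf (iii)} The first two items are \eqref{eq:growth} and (ii). A function with $|\nabla f|\leq1$ has a representative which is $1$-Lipschitz for the Riemannian distance of $M$, and this extends to $\X$. Finally, for fixed $i$ the function $\zeta_i(1-\xi_j)$ equals $1$ on a neighbourhood of $Z\cap B_i(o)$, and tends to $0$ in $H$ as $j\to\infty$ by (i).
\end{proof}

\subsection{Bounded gradients and the Bochner inequality}
Suppose that $Z$ is $0$-polar. For $\tau>0$ and $f\in L^2(\mm)$, the resolvent $J_\tau f$ is the unique minimiser on $H$ of
\[
E(v):=\frac12\int|\nabla v|^2+\frac1{2\tau}\int(v-f)^2.
\]
Equivalently, $u=J_\tau f$ is the element of $D(\Delta)$ solving $u-\tau\Delta u=f$. The operator $J_\tau$ is bounded from $L^2(\mm)$ to $H$, and $J_\tau f$ is smooth on $M$ if $f$ is. The following is a variant of the criterion in \cite{Honda}.

\begin{proposition}[Reduction to a Lipschitz bound]\label{prop:criterion}
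Let $Z$ be $0$-polar and $\Ric_N\geq K$ on $M$. Suppose that, for some $\tau>0$, the function $|\nabla J_\tau f|$ is bounded for every $f\in C_c^\infty(M)$. Then $(\X,\sfd,\mm)$ is $\RCD(K,N)$.
\end{proposition}
\begin{proof}
Only \eqref{eq:BE} remains to be proved. Consider first $u=J_\tau f$ with $f\in C_c^\infty(M)$, and note that $\Delta u=(u-f)/\tau\in H$. Multiply the identity in \eqref{eq:bochner} by $\xi_j^2$, integrate by parts and use Young's inequality:
\[
\frac12\int\xi_j^2|\Hess\,u|^2\leq2\int|\nabla u|^2|\nabla\xi_j|^2+\int\big(|K||\nabla u|^2+|\nabla u||\nabla\Delta u|\big).
\]
By \eqref{eq:cutoff2} and Fatou's lemma $|\Hess\,u|\in L^2(\mm)$. As $|\nabla u|$ is bounded, it follows that $|\nabla u|^2\in H$. Let $h$ be as in Definition \ref{def:rcd}. Since $\xi_jh\to h$ in $H$,
\[
\frac12\int|\nabla u|^2\Delta h=-\frac12\lim_{j\to\infty}\int\la\nabla|\nabla u|^2,\nabla(\xi_jh)\ra=\lim_{j\to\infty}\int\xi_jh\,\frac12\Delta|\nabla u|^2.
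\]
Now \eqref{eq:bochner} and dominated convergence give \eqref{eq:BE}.

For a general $u\in D(\Delta)$ with $\Delta u\in H$, choose $f_i\in C_c^\infty(M)$ converging in $H$ to $u-\tau\Delta u$. Then $u_i:=J_\tau f_i\to u$ and $\Delta u_i=(u_i-f_i)/\tau\to\Delta u$ in $H$. Since $h$ and $\Delta h$ are bounded, \eqref{eq:BE} passes to the limit.
\end{proof}

\section{Main result}

\subsection{A Lipschitz estimate for the resolvent}
In this subsection we assume that $Z$ is $\gamma$-polar for some $\gamma>1$, and that $\Ric_\infty\geq-k$ for some $k\geq0$. We fix $\tau>0$ with $k\tau<1$.

\begin{theorem}[Lipschitz estimate]\label{thm:lip}
For every $f\in C_c^\infty(M)$ it holds that
\[
|\nabla J_\tau f|\leq\frac{\|\nabla f\|_{L^\infty}}{1-k\tau}\qquad\text{on }M.
\]
\end{theorem}

The case of constant $f$ is trivial. By linearity we may therefore fix $f$ with
\begin{equation}\label{eq:normal}
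\|\nabla f\|_{L^\infty}=1-k\tau,
\end{equation}
and we have to show that $|\nabla J_\tau f|\leq1$.

Choose a smooth, concave, non-decreasing function $\rho:[0,\infty)\to[0,2]$ with $\rho(t)=t$ on $[0,1]$. For $\eta\in(0,1)$ put
\[
\rho_\eta(t):=(1-\eta)\rho(t)+\eta t,\qquad F_\eta(t):=\int_0^t\rho_\eta(r)\,\d r.
\]
By concavity, for all $t>0$ we have
\begin{equation}\label{eq:rho}
\eta\leq\rho_\eta'(t)\leq\frac{\rho_\eta(t)}t\leq\min\Big\{1,\frac2t+\eta\Big\}.
\end{equation}
Thus $\eta t^2/2\leq F_\eta(t)\leq t^2/2$. Moreover $F_\eta(t)=t^2/2$ on $[0,1]$, and $F_\eta(t)\geq t/2$ on $[1,\infty)$. The functional
\[
E_\eta(v):=\int F_\eta(|\nabla v|)+\frac1{2\tau}\int(v-f)^2
\]
is continuous, strictly convex and coercive on $H$. Let $u_\eta$ be its minimiser and $s_\eta:=|\nabla u_\eta|$. Comparison with $v=0$ gives
\begin{equation}\label{eq:energy}
\int u_\eta^2+\int_{\{s_\eta>1\}}s_\eta+\eta\int s_\eta^2\leq C.
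\end{equation}
Here and in the rest of the subsection $C$ depends only on $f,\tau,k,\gamma$.

The integrand $p\mapsto F_\eta(|p|)$ is smooth on $TM$, because it is quadratic near the zero section. By \eqref{eq:rho} its fibrewise Hessian lies between $\eta$ and $1$. The interior regularity theory for uniformly elliptic quasilinear equations \cite[Chapters 4--5]{LU} therefore shows that $u_\eta$ is smooth on $M$. It solves
\begin{equation}\label{eq:EL}
\div W=\frac{u_\eta-f}\tau,\qquad\text{where }W:=\frac{\rho_\eta(s_\eta)}{s_\eta}\nabla u_\eta.
\end{equation}
In the next two lemmas we write $u,s$ for $u_\eta,s_\eta$. On $\{s>0\}$ we put $\nu:=\nabla u/s$ and
\[
A:=\rho_\eta'(s)\,\nu\otimes\nu+\frac{\rho_\eta(s)}s\,({\rm Id}-\nu\otimes\nu).
\]
By \eqref{eq:rho}, this symmetric endomorphism satisfies
\begin{equation}\label{eq:A}
0<A\leq\Big(\frac2s+\eta\Big){\rm Id}.
\end{equation}

\begin{lemma}[Bernstein inequality]\label{lem:bernstein}
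On $\{s>0\}$ it holds that
\begin{equation}\label{eq:bernstein}
\div(A\nabla s)\geq\frac{1-k\tau}\tau\,(s-1).
\end{equation}
\end{lemma}
\begin{proof}
Regard $S:=\Hess\,u$ as an endomorphism. Then $\nabla s=S\nu$ and $\nabla W=A\circ S$, so that $\nabla_{\nabla u}W=sA\nabla s$. We apply \eqref{eq:commute} with $\Phi=\nabla u$. The left hand side is
\[
\div(sA\nabla s)=s\,\div(A\nabla s)+\la A\nabla s,\nabla s\ra.
\]
On the right hand side, using an orthonormal basis $(e_i)$ with $e_1=\nu$, we have
\[
\tr(A\circ S\circ S)=\sum_i\la ASe_i,Se_i\ra\geq\la A\nabla s,\nabla s\ra.
\]
Furthermore $\Ric_\infty(W,\nabla u)\geq-k\rho_\eta(s)s\geq-ks^2$. By \eqref{eq:EL} and \eqref{eq:normal},
\[
\la\nabla u,\nabla\div W\ra=\frac{s^2-\la\nabla u,\nabla f\ra}\tau\geq\frac{s^2-(1-k\tau)s}\tau.
\]
Adding these inequalities and dividing by $s$ gives \eqref{eq:bernstein}.
\end{proof}

Define $\beta(t):=(1+\log t)^{\gamma-1}-1$ for $t\geq1$, and $\beta(t):=0$ for $t\leq1$. Since $\gamma>1$, the function $\beta$ is positive and increasing on $(1,\infty)$. There it satisfies
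\begin{equation}\label{eq:beta}
\frac{\beta(t)^2}{\beta'(t)}\leq\frac{t\,(1+\log t)^\gamma}{\gamma-1}.
\end{equation}

\begin{lemma}[Cutting off the singular set]\label{lem:caccioppoli}
Let $\xi_j$ be as in Lemma \ref{lem:cutoff}. There is a sequence $\eps_j\to0$, independent of $\eta$, such that
\begin{equation}\label{eq:caccioppoli}
\int\xi_j^2\,\beta(s)\,(s-1)\leq\eps_j+C\sqrt\eta\,\|\nabla\xi_j\|^2_{L^\infty}.
\end{equation}
\end{lemma}
\begin{proof}
The function $\xi_j^2\beta(s)$ is non-negative and Lipschitz, with compact support in $\{s>0\}$. Testing \eqref{eq:bernstein} with it and completing the square, we obtain
\[
\begin{split}
\frac{1-k\tau}\tau\int\xi_j^2\beta(s)(s-1)&\leq-\int_{\{s>1\}}\Big(\xi_j^2\beta'(s)\la A\nabla s,\nabla s\ra+2\xi_j\beta(s)\la A\nabla s,\nabla\xi_j\ra\Big)\\
&\leq\int_{\{s>1\}}\frac{\beta(s)^2}{\beta'(s)}\la A\nabla\xi_j,\nabla\xi_j\ra.
\end{split}
\]
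The factor $s$ coming from \eqref{eq:beta} cancels against the factor $1/s$ in \eqref{eq:A}. This is the point of the construction, and it gives
\begin{equation}\label{eq:key}
\int\xi_j^2\beta(s)(s-1)\leq C\int_{\{s>1\}}(1+\log s)^\gamma|\nabla\xi_j|^2+C\eta\int_{\{s>1\}}s\,(1+\log s)^\gamma|\nabla\xi_j|^2.
\end{equation}
Fix $C_\gamma$ such that $(1+\log t)^\gamma\leq C_\gamma\sqrt t$ for $t\geq1$. By \eqref{eq:energy},
\[
\eta\int_{\{s>1\}}s^{3/2}\leq\sqrt\eta\,\Big(\int_{\{s>1\}}s\Big)^{1/2}\Big(\eta\int s^2\Big)^{1/2}\leq C\sqrt\eta.
\]
Hence the last term of \eqref{eq:key} is at most $C\sqrt\eta\,\|\nabla\xi_j\|_{L^\infty}^2$.

For the other term we use that, for every $\delta\in(0,1)$, there is $C_\delta$ such that
\[
a^2(1+\log t)^\gamma\leq\delta t+C_\delta\,a^2\log^\gamma(e+a)\qquad\text{for all }a\geq0,\ t\geq1.
\]
Indeed, if $C_\gamma a^2\leq\delta\sqrt t$, then the left hand side is at most $\delta t$. Otherwise $t\leq(C_\gamma a^2/\delta)^2$, so that $1+\log t$ is bounded by $\log(e+a)$ times a constant depending on $\delta$ and $\gamma$. Together with \eqref{eq:cutoff} and \eqref{eq:energy}, this yields
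\[
\int_{\{s>1\}}(1+\log s)^\gamma|\nabla\xi_j|^2\leq C\Big(\delta+\frac1{j^2}\Big)+2C_\delta\int a_j^2\log^\gamma(e+a_j).
\]
The infimum over $\delta$ of the right hand side does not depend on $\eta$, and tends to $0$ as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Choose $\eta_j>0$ so small that the right hand side of \eqref{eq:caccioppoli} tends to zero, and put $u_j:=u_{\eta_j}$ and $s_j:=|\nabla u_j|$. By \eqref{eq:energy}, along a subsequence $u_j\rightharpoonup v$ weakly in $L^2(\mm)$.

\smallskip\noindent\textsc{The limit is $1$-Lipschitz.} Let $\Phi$ be a smooth vector field with compact support in $M$. We have $\div(\xi_j^2\Phi)\to\div\,\Phi$ strongly in $L^2(\mm)$, by \eqref{eq:cutoff2} and dominated convergence. For every $\delta>0$ we have $s_j\leq1+\delta+\beta(s_j)(s_j-1)/\beta(1+\delta)$. Therefore
\[
\Big|\int v\,\div\,\Phi\Big|=\lim_{j\to\infty}\Big|\int\xi_j^2\la\Phi,\nabla u_j\ra\Big|\leq(1+\delta)\int|\Phi|+\frac{\|\Phi\|_{L^\infty}}{\beta(1+\delta)}\lim_{j\to\infty}\int\xi_j^2\beta(s_j)(s_j-1).
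\]
The last limit is zero and $\delta$ is arbitrary. Hence $v$ is locally Lipschitz on $M$, with $|\nabla v|\leq1$.

\smallskip\noindent\textsc{The limit solves the linear equation.} The convex function $F_\eta$ lies above its tangent line at any $r\in[0,1]$, that is, $F_\eta(t)\geq rt-r^2/2$. Consequently, for $\Phi$ as above with $|\Phi|\leq1$,
\[
\liminf_{j\to\infty}\int F_{\eta_j}(s_j)\geq\lim_{j\to\infty}\int\Big(-u_j\,\div\,\Phi-\frac{|\Phi|^2}2\Big)=\int\Big(\la\Phi,\nabla v\ra-\frac{|\Phi|^2}2\Big).
\]
Since $|\nabla v|\leq1$, the supremum of the right hand side over such $\Phi$ is $\frac12\int|\nabla v|^2$. Using also the weak lower semicontinuity of the $L^2$ norm, the minimality of $u_j$ and the inequality $E_\eta\leq E$, we find that $v\in H$ and
\[
E(v)\leq\liminf_{j\to\infty}E_{\eta_j}(u_j)\leq\liminf_{j\to\infty}E_{\eta_j}(J_\tau f)\leq E(J_\tau f).
\]
As $E$ has a unique minimiser, $v=J_\tau f$. Thus $|\nabla J_\tau f|\leq1$.
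\end{proof}

\subsection{Removability}
We can now prove the main theorem.

\begin{theorem}[Removable sets for the $\RCD$ condition]\label{thm:main}
Let $(M,g,\mm)$ be a connected, possibly incomplete, weighted Riemannian manifold of dimension $n$ satisfying \eqref{eq:growth}, and let $\X$ be its metric completion. Let $K\in\R$ and $N\in[n,\infty]$. Suppose that $\Ric_N\geq K$ on $M$, and that $Z=\X\setminus M$ is $\gamma$-polar for some $\gamma>1$.

Then $(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space. If $\mm={\rm vol}_g$ and $N=n$, it is non-collapsed.
\end{theorem}
\begin{proof}
We have $\Ric_\infty\geq\Ric_N\geq-|K|$. Theorem \ref{thm:lip} thus provides the hypothesis of Proposition \ref{prop:criterion}, and the first claim follows. If $N=n$, the Bishop--Gromov inequality gives $\mm(B_r(x))\geq c\,r^n$ for $r\leq1$, with $c>0$ uniform for $x$ in bounded sets. By Vitali's covering lemma, $\mm$-null sets are then $\mathcal H^n$-null. In particular $\mathcal H^n(Z)=0$. If $\mm={\rm vol}_g$, then $\mm=\mathcal H^n$ on $M$, and therefore on $\X$.
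\end{proof}

\begin{remark}{\rm
For $N<\infty$ the conclusion includes that $\X$ is locally compact, that $\mm$ is locally doubling, and that ${\rm diam}(M)\leq\pi\sqrt{(N-1)/K}$ if $K>0$. None of these was assumed, and neither was any convexity of $M$ in $\X$.
\fr}\end{remark}

\begin{corollary}[Uniformly Euclidean metrics]\label{cor:Linfty}
Let $(Y,g_0)$ be a closed connected Riemannian manifold of dimension $n\geq3$, and let $\Sigma\subset Y$ be closed with $\dim_{\mathcal H}\Sigma<n-2$. Let $g$ be a smooth metric on $M:=Y\setminus\Sigma$ with
\[
C^{-1}g_0\leq g\leq Cg_0,\qquad\Ric_g\geq K.
\]
Then the completion of $(M,g)$ is a non-collapsed $\RCD(K,n)$ space, bi-Lipschitz homeomorphic to $Y$.
\end{corollary}
\begin{proof}
A closed set of zero $\mathcal H^{n-1}$-measure does not affect Riemannian distances. Hence $M$ is connected and its completion is bi-Lipschitz homeomorphic to $Y$.

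Fix $q>2$ with $\mathcal H^{n-q}(\Sigma)=0$. For each $j$, cover $\Sigma$ by finitely many $g_0$-balls $B_{r_i}(x_i)$ centred on $\Sigma$, with $r_i\leq1/j$ and $\sum_ir_i^{n-q}\leq1/j$. Put
\[
\chi_j:=\min_i\big(\sfd_{g_0}(x_i,\cdot)/r_i-1\big)^+\wedge1.
\]
Then $\chi_j\in{\rm Lip}_c(M)$, $\chi_j\to1$ on $M$, and $\int|\nabla\chi_j|^q\leq C'\sum_ir_i^{n-q}\to0$. So Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Singular K\"ahler--Einstein spaces}
Let $Y$ be a compact connected normal K\"ahler space of complex dimension $m$, with K\"ahler form $\omega_0$, and let $M:=Y_{\rm reg}$. Fix a resolution $\pi:\tilde Y\to Y$ which is an isomorphism over $M$, such that $\tilde Y$ carries a K\"ahler form $\tilde\omega$ and $D:=\tilde Y\setminus M$ is a divisor. Let $\sigma$ be the canonical section of $\mathcal O(D)$. Choose a smooth Hermitian norm for which
\[
\psi:=\log|\sigma|^2\leq-1.
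\]
On $M$ we have $dd^c\psi=-\Theta$, where $\Theta$ is a smooth closed form on $\tilde Y$ representing $c_1(\mathcal O(D))$.

We consider K\"ahler metrics $\omega$ on $M$ such that, for some $c,b>0$,
\begin{equation}\label{eq:kahler}
\omega=\omega_0+dd^c\varphi\ \text{ with }\varphi\in C^\infty(M)\cap L^\infty(M),\qquad\omega\geq c\,|\sigma|^b\,\tilde\omega.
\end{equation}
The potential $\varphi$ extends to a bounded $\pi^*\omega_0$-plurisubharmonic function on $\tilde Y$. We use the following facts of Bedford--Taylor theory \cite{BT}, \cite[Chapter III, \S3]{Dem}. The powers $\omega^l$ are closed positive currents on $\tilde Y$, cohomologous to $\pi^*\omega_0^l$. By the Chern--Levine--Nirenberg inequality, every quasi-plurisubharmonic function, in particular $\psi$, is integrable with respect to $\omega^l\wedge\tilde\omega^{m-l}$. Thus these measures do not charge $D$, and $(M,\omega)$ has finite volume.

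\begin{lemma}[The singular locus is $2$-polar]\label{lem:kahler}
Assume \eqref{eq:kahler}. Then $|\nabla\psi|\in L^2(M,\omega)$, and the functions $\chi_j:=(2+\psi/j)^+\wedge1$ satisfy the requirements of Definition \ref{def:polar} with $\gamma=2$.
\end{lemma}
\begin{proof}
Since $Y$ is normal, $\pi(D)$ has dimension at most $m-2$. Hence
\[
\int_M\Theta\wedge\omega^{m-1}=\int_{\tilde Y}\Theta\wedge\pi^*\omega_0^{m-1}=\int_D\pi^*\omega_0^{m-1}=0.
\]
For $t>0$ the function $(\psi+t)^+=\max\{\psi,-t\}+t$ belongs to ${\rm Lip}_c(M)$. Integrating by parts on $M$ and using the previous identity, we get
\[
\begin{split}
\int_{\{\psi>-t\}}d\psi\wedge d^c\psi\wedge\omega^{m-1}&=\int_M(\psi+t)^+\,\Theta\wedge\omega^{m-1}\\
&=\int_M\max\{\psi,-t\}\,\Theta\wedge\omega^{m-1}\leq C\int_M|\psi|\,\tilde\omega\wedge\omega^{m-1}.
\end{split}
\]
The last integral is finite and independent of $t$, so $|\nabla\psi|\in L^2$.

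Clearly $\chi_j\in{\rm Lip}_c(M)$ and $\chi_j\to1$. The gradient of $\chi_j$ equals $\nabla\psi/j$ on $\{-2j<\psi<-j\}$, and vanishes a.e.\ elsewhere. The lower bound in \eqref{eq:kahler} gives $|\nabla\psi|\leq Ce^{C|\psi|}$, whence $\log(e+|\nabla\chi_j|)\leq Cj$. Therefore
\[
\int|\nabla\chi_j|^2\log^2\big(e+|\nabla\chi_j|\big)\leq C\int_{\{\psi<-j\}}|\nabla\psi|^2\longrightarrow0.\qedhere
\]
\end{proof}

Together with Theorem \ref{thm:main}, the lemma proves the following.

\begin{theorem}[K\"ahler spaces]\label{thm:kahler}
Let $\omega$ satisfy \eqref{eq:kahler}, and suppose that $\Ric\geq K$ on $Y_{\rm reg}$. Then the metric completion of $(Y_{\rm reg},\omega)$ is a non-collapsed $\RCD(K,2m)$ space.
\end{theorem}

Suppose now that $Y$ has klt singularities, and let $\omega$ be a singular K\"ahler--Einstein metric in the sense of \cite{EGZ,BBEGZ}. It is proved there that $\omega$ has a bounded potential which is smooth on $M$. The Laplacian estimate from which smoothness is deduced, obtained by Tsuji's trick, reads
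\[
\omega\leq C|\sigma|^{-b}\,\tilde\omega\quad\text{on }M
\]
for some $b,C>0$; see \cite[Section 3]{EGZ} and the proof of \cite[Theorem B.1]{BBEGZ}. By the Monge--Amp\`ere equation, $\omega^m/\tilde\omega^m$ is comparable to a product of powers of the defining sections of the components of $D$. So $\omega^m\geq c|\sigma|^{b'}\tilde\omega^m$ for some $b',c>0$. These two inequalities bound the smallest eigenvalue of $\omega$ with respect to $\tilde\omega$ from below by a power of $|\sigma|$. Thus \eqref{eq:kahler} holds.

\begin{corollary}[Singular K\"ahler--Einstein spaces are $\RCD$]\label{cor:KE}
Let $Y$ be a compact connected normal K\"ahler space of dimension $m$ with klt singularities. Let $\omega$ be a singular K\"ahler--Einstein metric on $Y$, with Einstein constant $\lambda\in\R$. Then the metric completion of $(Y_{\rm reg},\omega)$ is a non-collapsed $\RCD(\lambda,2m)$ space.
\end{corollary}

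Theorem \ref{thm:main} does not require compactness, so it can be applied to the universal cover of $Y_{\rm reg}$ as well. We need the following known form of the Schwarz lemma, of which we include a proof.

\begin{lemma}\label{lem:schwarz}
Let $Y\subset\mathbb P^L$ be projective, let $\omega_0$ be the Fubini--Study form, and let $\omega$ be as in Theorem \ref{thm:kahler}. Then $\omega\geq c\,\omega_0$ on $M$ for some $c>0$.
\end{lemma}
\begin{proof}
Put $T:=\tr_\omega\omega_0$. The Chern--Lu inequality for the inclusion $M\subset\mathbb P^L$ gives $\tr_\omega dd^c\log T\geq-C-CT$, while $\tr_\omega dd^c\varphi=m-T$. Hence $v:=\log T-(C+1)\varphi$ satisfies $\tr_\omega dd^cv\geq T-C'$. As $\varphi$ is bounded, $w:=(v-t)^+$ is subharmonic for $t$ large. By \eqref{eq:kahler} we have $w\leq C|\psi|$. The Caccioppoli inequality and Lemma \ref{lem:kahler} give
\[
\int\chi_j^2|\nabla w|^2\leq4\int w^2|\nabla\chi_j|^2\leq C\int_{\{\psi<-j\}}|\nabla\psi|^2\longrightarrow0.
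\]
So $w$ is constant, and $T$ is bounded.
\end{proof}

\begin{theorem}[Fundamental group of the regular locus]\label{thm:pi1}
Let $Y$ be a normal complex projective variety of dimension $m$, with klt singularities and torsion canonical class. Then $\pi_1(Y_{\rm reg})$ has a finite index subgroup isomorphic to $\Z^l$, with $l\leq2m$.
\end{theorem}
\begin{proof}
By \cite[Theorem 7.5]{EGZ} there is a singular Ricci-flat metric $\omega$ in the class of the Fubini--Study form. Let $p:\hat M\to M$ be the universal cover, with the pulled back metric. Fix $\hat o\in\hat M$ and put $\Gamma:=\pi_1(M)$.

\smallskip\noindent\textsc{Growth of the cover.} Braun \cite{Braun} proved that every point of a klt variety has a neighbourhood whose regular part has finite fundamental group. Cover $Y$ by finitely many open sets $U_i$ such that each $U_i\cap M$ is connected, with fundamental group of order at most $d$. Since $Y$ is normal, we can choose a second finite open cover $(O_a)$ with each $O_a\cap M$ connected. We take it so fine that each $O_a$, together with all the $O_{a'}$ meeting it, lies in a single $U_i$.

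Call a \emph{sheet} any connected component of some $p^{-1}(O_a\cap M)$. A sheet and all the sheets meeting it lie in one component of some $p^{-1}(U_i\cap M)$, and this component is a covering of degree at most $d$. Hence $p$ is at most $d$-to-one on each sheet, and each sheet meets a uniformly bounded number of others. By Lemma \ref{lem:schwarz}, a path of length at most $R$ in $\hat M$ projects to a path of Fubini--Study length at most $CR$. Using a Lebesgue number for $(O_a)$, we see that the path is covered by a chain of at most $C(R+1)$ sheets. It follows that
\begin{equation}\label{eq:mult}
p\text{ is at most }Ce^{CR}\text{-to-one on }B_R(\hat o),\text{ for every }R>0.
\end{equation}

\smallskip\noindent\textsc{The completion of the cover is $\RCD$.} By \eqref{eq:mult} the volume of $B_R(\hat o)$ is at most $Ce^{CR}$, so \eqref{eq:growth} holds on $\hat M$. Next, a bounded subset of $\hat M$ lying over a compact subset of $M$ is relatively compact. Indeed, cover the latter by finitely many small, evenly covered, compact balls; by \eqref{eq:mult}, only finitely many of their lifts meet a given bounded set. Therefore, with $\chi_j$ as in Lemma \ref{lem:kahler}, the functions
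\[
\hat\chi_j:=(\chi_j\circ p)\cdot\big((2-\sfd(\hat o,\cdot)/j)^+\wedge1\big)
\]
belong to ${\rm Lip}_c(\hat M)$. On any ball they agree with $\chi_j\circ p$ for $j$ large. By \eqref{eq:mult} and Lemma \ref{lem:kahler}, they satisfy Definition \ref{def:polar} with $\gamma=2$. Theorem \ref{thm:main} shows that the completion $\hat\X$ of $\hat M$ is $\RCD(0,2m)$.

\smallskip\noindent\textsc{Conclusion.} The group $\Gamma$ acts on $\hat\X$ by isometries, and the action is proper by \eqref{eq:mult}. The completion of $M$ is an $\RCD(0,2m)$ space of finite measure. It is therefore bounded, since by Bishop--Gromov an unbounded one has at least linear volume growth. Hence the action is cocompact.

We finish with the argument of Cheeger and Gromoll \cite{CG}; compare \cite{MW}. By the splitting theorem \cite{GigliSplit}, $\hat\X=\R^l\times\X'$, where $l\leq2m$ and $\X'$ contains no line. Every line in $\hat\X$ then has constant $\X'$-component, so every isometry of $\hat\X$ is a product of isometries of the two factors. The proper geodesic space $\X'$ has a cocompact group of isometries and contains no line, so it is compact. Thus $\Gamma$ acts properly and cocompactly on $\R^l$. By Bieberbach's theorem, a finite index subgroup of $\Gamma$ is an extension of $\Z^l$ by a finite group. Such an extension contains a copy of $\Z^l$ with finite index.
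\end{proof}

\subsection{Vector fields and critical sets on the completion}
On the spaces given by Theorem \ref{thm:main}, the tangent $L^0(\Cap)$-module of \cite{DGP} has a concrete description. By \cite[Theorem 2.6]{DGP}, the couple $\big(L^0_\Cap(T\X),\bar\nabla\big)$ is characterised by two properties of the linear map $\bar\nabla$. First, for every test function $f$, the norm $|\bar\nabla f|$ is the quasi-continuous representative of $|Df|$. Second, the elements which agree with gradients of test functions on the pieces of a countable Borel partition are dense.

\begin{proposition}[Capacitary calculus]\label{prop:module}
In the setting of Theorem \ref{thm:main}, the following hold:
\begin{itemize}
\item[$\rm i)$] $L^0_\Cap(T\X)$ is isomorphic to the module of Borel sections of $TM$, identified up to equality $\Cap$-a.e. In particular, it is free of rank $n$.
\item[$\rm ii)$] If $u$ is a non-constant harmonic function on a connected open set $U\subset\X$, then the set where the quasi-continuous representative of $|Du|$ vanishes has zero capacity.
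\end{itemize}
\end{proposition}
\begin{proof}
Recall that $\Cap(Z)=0$. In a chart of $M$, the $\Cap$-null sets are the Euclidean ones.\\
{\bf (i)} A Borel orthonormal frame identifies the module of Borel sections with $L^0(\Cap)^n$. A test function $f$ belongs to $W^{2,2}_{\rm loc}(M)$ by elliptic regularity. Let $\bar\nabla f$ be the section whose components in charts are the quasi-continuous representatives of those of $\nabla f$. Its norm is quasi-continuous and equals $|Df|$ $\mm$-a.e., which is the first property.

For the second, choose a sequence of functions $f_i\in C_c^\infty(M)$ whose gradients are dense in every tangent space. These are test functions on $\X$. Given a Borel section $v$ and $\eps>0$, partition $M$ according to the first index $i$ for which $|v-\nabla f_i|<\eps$. This gives an approximation of $v$ of the required form, with uniform error $\eps$.\\
{\bf (ii)} For $x\in\X$, any two points of $B_r(x)\cap M$ are joined by a path in $B_{3r}(x)\cap M$, by the definition of $\sfd$. Hence $U\cap M$ is connected. On this set $u$ is smooth and non-constant, so by unique continuation and \cite{NV} its critical set has locally finite $\mathcal H^{n-2}$-measure. Such sets have zero capacity.
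\end{proof}

We end with the example showing that the hypotheses cannot be relaxed.

\begin{example}[Cones of angle larger than $2\pi$]\label{ex:cone}{\rm
Let $\alpha>2\pi$, and let $M:=(0,\infty)\times(\R/\alpha\Z)$ with the flat metric $\d r^2+r^2\d\theta^2$. Then $Z$ consists of the vertex.

The set $Z$ is $1$-polar. Put $t:=\log(1/r)$. Let $\chi_j$ be equal to $1$ for $t\leq e^j$, to $2-(\log t)/j$ for $e^j\leq t\leq e^{2j}$, and to $0$ for $t\geq e^{2j}$. In the middle region $|\nabla\chi_j|=e^t/(jt)$, so $\log(e+|\nabla\chi_j|)\leq2t$. Hence
\[
\int|\nabla\chi_j|^2\log\big(e+|\nabla\chi_j|\big)\leq\alpha\int_{e^j}^{e^{2j}}\frac{2t}{j^2t^2}\,\d t=\frac{2\alpha}j\longrightarrow0.
\]
It remains to multiply $\chi_j$ by a cut-off at $r\approx j$ to make its support compact.

The completion is not $\RCD(K,\infty)$ for any $K$. Let $\kappa:=2\pi/\alpha<1$ and $u:=\zeta(r)\,r^\kappa\cos(\kappa\theta)$, where $\zeta$ is smooth, equal to $1$ near $0$ and to $0$ for large $r$. Then $u\in H$ and $\Delta u\in C_c^\infty(M)$, so $u\in D(\Delta)$ by Proposition \ref{prop:sobolev}. On an $\RCD(K,\infty)$ space this would force $|Du|\in W^{1,2}(\X)$, by \cite[Corollary 3.3.9]{Gigli} and \cite[Lemma 2.5]{DGP}. But near the vertex $|Du|=\kappa r^{\kappa-1}$, whose gradient is not square integrable.

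There are two consequences.
\begin{itemize}
\item[a)] Theorem \ref{thm:main} fails for $\gamma=1$. A fortiori, $\Cap(Z)=0$ is not sufficient.
\item[b)] The bound on the dimension in Corollary \ref{cor:Linfty} is optimal. Take the product of a flat $(n-2)$-torus with a closed flat surface having a cone point of angle $\alpha$. Its metric is uniformly Euclidean, and flat outside a submanifold of dimension $n-2$. The same function $u$, with $\zeta$ supported near the cone point, shows that it is not an $\RCD$ space.
\end{itemize}
\fr}\end{example}

\end{document}
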